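\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[text={426pt,605pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assum}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title{The Lifetime of an SIS Epidemic on an Arbitrary Network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic SIS epidemic, or contact process, on an arbitrary finite undirected weighted network. The basic reproduction number $R_0$ decides the fate of the deterministic SIS model, but it does not determine how long the stochastic epidemic lasts. We bound the logarithm of the mean extinction time from above and from below by the same explicit optimization problem over sets of individuals. This gives a threshold theorem in which $R_0$ is replaced by a connected reproduction number. The conditions for persistence and for extinction differ only by a power of the logarithm of the maximal degree, whatever the size and the geometry of the network. As an application, we find the endemic threshold of every uniformly sparse sequence of graphs, up to such a factor.
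\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

\subsubsection{The deterministic SIS model}
Consider a finite population $\Omega$ in which an infected individual $y$ contaminates $x$ at rate $w(x,y)$, and becomes susceptible again at rate $1$. If correlations between individuals are neglected, the probability $u(t,x)$ that $x$ is infected at time $t$ solves:
\begin{equation}\label{eq:SIS}
 \partial_t u(t,x)=(1-u(t,x))\sum_{y\in\Omega}w(x,y)\,u(t,y)-u(t,x).
\end{equation}
Let $R_0$ be the spectral radius of $w$. Lajmanovich and Yorke \cite{LY} proved that, on a connected network, the disease vanishes when $R_0\le1$ and settles at a unique endemic level when $R_0>1$. Delmas, Dronnier and Zitt \cite{DDZ} extended this dichotomy to infinite-dimensional kernels. They present their equation as a limit of mean-field approximations of epidemics on large graphs, either dense (graphons) or of bounded degree (graphings).

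\subsubsection{The stochastic model}
The epidemic which \eqref{eq:SIS} approximates is the contact process of Harris \cite{Harris}. In a finite population it always dies out, and the disease is called endemic when the extinction time $\tau$ is very large. One half of the dichotomy remains true: if $R_0$ stays below $1$, then $\E[\tau]=O(\log|\Omega|)$, see \cite{GMT}. The other half fails. One individual with many contacts is enough to make $R_0$ large, and the infection may then stay near this individual and soon disappear \cite{GDOM}. On the other hand, distant well-connected individuals can reinfect each other and keep the disease alive much longer than any of them would alone \cite{CD}. The competition between these effects is at the center of the debate on epidemic thresholds in networks, see the survey \cite{PCVV}.

\subsubsection{Towards a general criterion}
This article has two goals:
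\begin{itemize}
\item find an explicit functional of the network which controls $\E[\tau]$ from both sides, with no assumption of randomness, regularity, expansion or local tree structure;
\item deduce a substitute for $R_0$, and a threshold theorem, for the stochastic model.
\end{itemize}

\subsection{The model}
Let $\Omega$ be a set of $n$ individuals. The following assumption is in force in the whole paper.

\begin{assum}\label{A}
The kernel $w\colon\Omega^2\to[0,1]$ is symmetric and vanishes on the diagonal. The number $\Delta\ge3$ is such that every $x$ has at most $\Delta$ neighbors, that is, individuals $y$ with $w(x,y)>0$.
\end{assum}

We set $L=\log\Delta$ and $w(S,y)=\sum_{x\in S}w(x,y)$, and we define $w(S,T)$ similarly. The SIS process $(\xi_t)_{t\ge0}$ is the Markov process on the subsets of $\Omega$ in which each $x\in\xi_t$ is removed at rate $1$ and each $y\notin\xi_t$ is added at rate $w(\xi_t,y)$. We denote by $\tau$ the hitting time of $\emptyset$ when $\xi_0=\Omega$.

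\begin{example}[Graph model]\label{ex:graph}
If $w$ is $\lambda\in(0,1]$ times the adjacency matrix of a graph, then $\xi$ is the usual contact process with infection rate $\lambda$.
\end{example}

\begin{example}[Graphon form]
If $w(i,j)=\beta W(z_i,z_j)/n$ for $i\ne j$, with $W$ a graphon and $\beta\le n$, then $\xi$ is an individual-based version of the model of \cite{DDZ}.
\end{example}

\subsection{Definition of the connected reproduction number}
We attach two numbers to a non-empty set $S\subset\Omega$. Its \emph{mass} is:
\begin{equation}\label{eq:mass}
 M(S)=\sum_{y\in\Omega}\min\big(1,w(S,y)\big)^2 .
\end{equation}
If all of $S$ is infected, then $y$ catches the disease with probability of order $\min(1,w(S,y))$, and gives it back with a comparable probability. So $M(S)$ counts the individuals who would reinfect $S$ after a simultaneous recovery.

Give each edge $\{x,y\}$ the length $\ell(x,y)=1+L^{-1}\log(1/w(x,y))$. The \emph{length} $\ell(S)$ of $S$ is one plus the least total length of a tree containing $S$, and is infinite if there is no such tree. We always have $\ell(S)\ge|S|$. In Example~\ref{ex:graph} with $\lambda\ge1/\Delta$, we have $\ell(S)\le2|S|$ for connected $S$.

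For $p,m>0$, we define, with $\max\emptyset=0$:
\begin{equation}\label{eq:Lambda}
 \Lambda(p)=\max_{S}\,\big(M(S)-p\,\ell(S)\big)_+
 \quad\text{and}\quad
 \cR(m)=\max_{S\,:\,M(S)\ge m}\sqrt{\frac{M(S)}{\ell(S)}}\cdot
\end{equation}
The first quantity is the value of a prize-collecting Steiner tree problem. We call the second one the \emph{connected reproduction number} at scale $m$. As $M(S)\le\norm{w\mathbf 1_S}_2^2\le R_0^2|S|$, we have $\cR(m)\le R_0$. Thus $\cR(m)$ is a Rayleigh quotient like $R_0$, in which the test set must be large and must pay for being connected.

\begin{example}
We use the setting of Example~\ref{ex:graph}.
\begin{enumerate}[(i)]
\item \textbf{(Star.)} A vertex of degree $d$ has mass $\lambda^2d$ and length $1$. For small $\lambda$, this mass is the known order of the logarithm of the lifetime of a star \cite{BBCS}.
\item \textbf{(Regular graph.)} Take a connected $d$-regular graph with $1\le\lambda d\le d/\log d$. The union of a random set of density $1/(\lambda d)$ and of a connected dominating set of density $O(d^{-1}\log d)$ has mass of order $n$ and length $O(n/(\lambda d))$.
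\end{enumerate}
So the formula contains both the scale $\lambda\approx d^{-1/2}$ of hubs and the scale $\lambda\approx d^{-1}$ of homogeneous mixing.
\end{example}

\subsection{Long time behavior of the epidemic}
Our main result is the following.

\begin{theorem}\label{th:main}
There is a universal constant $C_0$ such that every network satisfying Assumption~\ref{A} has the following properties.
\begin{enumerate}[(i)]
\item\label{th:low} \textbf{(Persistence.)} We have:
\[
 \E[\tau]\ge\exp\big(C_0^{-1}\,\Lambda(C_0L)\big).
\]
\item\label{th:up} \textbf{(Extinction.)} We have:
\[
 \E[\tau]\le C_0\log(\e n)\,\exp\Big(C_0L^3\,\Lambda\big(C_0^{-1}L^{-3}\big)\Big).
\]
\item\label{th:thr} \textbf{(Threshold at every time scale.)} For all $m>0$, we have:
\begin{align*}
 \cR(m)^2\ge2C_0L&\quad\Longrightarrow\quad\E[\tau]\ge\e^{m/(2C_0)},\\
 \cR(m)^2\le C_0^{-1}L^{-3}&\quad\Longrightarrow\quad\E[\tau]\le C_0\log(\e n)\,\e^{C_0L^3m}.
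\end{align*}
\end{enumerate}
\end{theorem}

Properties \ref{th:low} and \ref{th:up} are proved in Sections~\ref{sec:low} and \ref{sec:up}. Property \ref{th:thr} follows from them and \eqref{eq:Lambda}. The factor $\log n$ is needed, since $n$ isolated individuals take that long to recover.

\begin{remark}[Precision]
The gap between the two bounds is a power of $\log\Delta$, and does not depend on $n$. We do not claim that this power is optimal. In particular the theorem does not locate the threshold up to a constant factor, and it is informative mainly when $\Delta$ is large.
\end{remark}

\subsection{Endemic thresholds of large networks}
Consider a sequence of networks $\Omega_n$ with a common $\Delta$ and with $|\Omega_n|\to\infty$; this covers the sequences which converge to a graphing. Say that the disease is \emph{endemic} if $\limsup_n|\Omega_n|^{-1}\log\E[\tau_n]>0$. Theorem~\ref{th:main}~\ref{th:thr} gives at once the following counterpart of the dichotomy in \cite{LY,DDZ}.

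\begin{corollary}\label{cor:seq}
Set $\cR_\infty=\lim_{\varepsilon\downarrow0}\limsup_n\cR_n(\varepsilon|\Omega_n|)$. The disease is endemic if $\cR_\infty^2>2C_0L$, and it is not endemic if $\cR_\infty^2<C_0^{-1}L^{-3}$.
\end{corollary}

For uniformly sparse graphs, such as planar graphs, the criterion becomes very simple. The mean-field threshold is then of order $\Delta^{-1/2}$. We show in Corollary~\ref{cor:sparse} that the true threshold is $d_*^{-1/2}$ up to powers of $L$, where $d_*$ is the largest mean degree of a connected set containing a positive fraction of the population.

\subsection{Discussion and related results}
On bounded time intervals, the equation of \cite{DDZ} is derived from the stochastic model in \cite{DFGTVZ}, for random graphs with diverging degrees. For the extinction time on a general graph, Ganesh, Massouli\'e and Towsley \cite{GMT} give a spectral condition for fast extinction and an isoperimetric condition for slow extinction; see also \cite{CatorDon}. These two conditions can be very far apart. Mountford, Mourrat, Valesin and Yao \cite{MMVY} and Schapira and Valesin \cite{SV} prove long survival on connected graphs when $\lambda$ exceeds the critical value of $\mathbb Z$, which is above the range considered here. Jahnel, L\"uchtrath and M\"onch \cite{JLM} bound the critical value of an infinite graph by a multiple of its percolation threshold, and observe that there is no converse. Much more is known on locally tree-like random graphs, see for example \cite{BBCS,CD,BNNS}.

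The closest work is that of M\'enard and Singh \cite{MS}. They merge hubs recursively into clusters whose weights add up, and deduce a sufficient condition for the existence of a subcritical phase. Castellano and Pastor-Satorras \cite{CPS} argue that such a merging explains the transition on power-law networks. Theorem~\ref{th:main} is a two-sided and quantitative form of this picture, which also covers the regions that are supercritical without containing any hub.

The proof rests on the following tools.
\begin{description}
\item[Contours] A Peierls argument shows that a connected and locally dense region survives for a time exponential in its mass. The symmetry of $w$ replaces the usual assumption of expansion.
\item[Strong disorder renormalization] We arrange these regions along a line, and repeatedly merge two of them or eliminate a weak one. The two moves are those of Hooyberghs, Igl\'oi and Vanderzande \cite{HIV}. See Liggett \cite{Lig92} for survival on an inhomogeneous line.
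\item[Multiscale analysis in $\ell^2$] For extinction, we remove the supercritical regions and put them back by increasing lifetime, in the spirit of \cite{FS,Klein}. We propagate operator norms, so the growth of the graph plays no role. The order is given by a variant of the moat-growing algorithm of Goemans and Williamson \cite{GW}.
\end{description}

\subsection{Structure of the paper}
Section~\ref{sec:pre} gathers the classical results that we use. Section~\ref{sec:low} treats persistence and Section~\ref{sec:up} treats extinction; they can be read independently. Section~\ref{sec:sparse} is devoted to sparse graphs.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
The letters $c$ and $C$ denote positive universal constants which may change from line to line. The norm $\norm{\cdot}$ of a matrix is its operator norm on $\ell^2$. It is monotone on matrices with non-negative entries.

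We use the graphical construction \cite{Lig99}, with time in $\mathbb R$. Each $x$ carries \emph{recovery marks} at rate $1$ and each ordered pair $(x,y)$ carries \emph{arrows} at rate $w(x,y)$, according to independent Poisson processes. A \emph{path} moves forward in time, may follow arrows, and avoids recovery marks. The \emph{process in $V\subset\Omega$} started from a given set at a given time consists of the points reached from it by paths which stay in $V$. It is increasing in $V$ and in the initial set. Let $P^V_t(x,y)$ be the probability that a path in $V$ joins $(x,0)$ to $(y,t)$, and let $w_V$ be the restriction of $w$ to $V$. Counting paths gives, entry by entry:
\begin{equation}\label{eq:first}
 P_t^V\le\e^{-t}\,\e^{t w_V}.
\end{equation}

\subsection{Three inequalities}
An event is \emph{decreasing} if it is preserved by deleting arrows and adding recovery marks. By the Harris inequality, decreasing events are positively correlated. We also need the two following results.

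\begin{lemma}[Finner \cite{Finner}]\label{lem:finner}
Let $\mathcal E_1,\dots,\mathcal E_r$ be events such that $\mathcal E_i$ depends only on the marks and arrows inside $V_i\subset\Omega$. If $\alpha_i>0$ and $\sum_{i\,:\,x\in V_i}\alpha_i\le1$ for all $x$, then $\P(\bigcap_i\mathcal E_i)\le\prod_i\P(\mathcal E_i)^{\alpha_i}$.
\end{lemma}

This is the generalized H\"older inequality, applied to the independent variables formed by the marks and outgoing arrows of each individual.

\begin{lemma}[{Bilu and Linial \cite[Lemma 3.3]{BL}}]\label{lem:BL}
Let $A$ be a real symmetric matrix with zero diagonal, whose rows have $\ell^1$ norm at most $d$. Assume that $|A(S,T)|\le\alpha\sqrt{|S||T|}$ for all disjoint sets $S$ and $T$, where $\alpha\le d$. Then $\norm A\le C\alpha(1+\log(d/\alpha))$.
\end{lemma}

\section{Persistence}\label{sec:low}

In this section $C_1$ is a large universal constant. The numerical inequalities below hold once $C_1$ is large enough.

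\subsection{Blocks}

\begin{definition}[Block]
A block is a pair of disjoint non-empty sets $X,Y\subset\Omega$ together with a kernel $0\le v\le w$ on $X\times Y$ such that:
\begin{enumerate}[(i)]
\item the non-zero values of $v$ are at least $\Delta^{-3}$, and $0<v(X,y)\le1$ for all $y\in Y$;
\item the matrix $J(x,x')=\sum_{y\in Y}v(x,y)v(x',y)$ is irreducible on $X$, and $J(x,X)\ge C_1L$ for all $x\in X$.
\end{enumerate}
Its mass is $m=J(X,X)$.
\end{definition}

Notice that $m\ge C_1L$, $|X|\le m$ and $|X\cup Y|\le2\Delta m$. The matrix $J$ is positive semi-definite. Each of its rows has at most $\Delta^2$ non-zero entries, and these are at least $\Delta^{-6}$.

\begin{lemma}\label{lem:extract}
For every $S$, there is a (possibly empty) family of pairwise disjoint blocks $X_i\cup Y_i$ with $X_i\subset S$ and total mass at least $M(S)-(2+2C_1L)|S|$.
\end{lemma}

\begin{proof}
In \eqref{eq:mass}, discard the terms $y\in S$ and the edges with $w<\Delta^{-2}$. This loses at most $2|S|$. Call $w'$ the remaining kernel, and set $v(x,y)=w'(x,y)/\max(1,w'(S,y))$. The corresponding matrix $J$ satisfies $J(S,S)\ge M(S)-2|S|$. Starting from $X=S$, remove from $X$ an individual with $J(x,X)<C_1L$ as long as there is one. Each removal lowers $J(X,X)$ by at most $2C_1L$. Take for $X_i$ the irreducible classes of what remains, and for $Y_i$ their neighbors for $v$. The sets $Y_i$ are disjoint by definition of $J$.
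\end{proof}

We fix a block and $x_0\in X$, and build an \emph{auxiliary process} $(A_j)_{j\ge0}$ of subsets of $X$. Keep each arrow between $x\in X$ and $y\in Y$ with probability $v(x,y)/w(x,y)$. For $y\in Y$ and $i\in\mathbb Z$, write the indicator that $y$ has no recovery mark in $[i,i+1]$ as the maximum of two independent Bernoulli variables $b_i(y)$ and $b_i'(y)$ with the same parameter.

Set $A_0=\{x_0\}$, and declare $x_0$ to be \emph{on} during $[0,1]$. For $j\ge0$, proceed as follows.
\begin{itemize}
\item Let $Y_j$ be the set of $y\in Y$ with $b'_{2j}(y)=b_{2j+1}(y)=b_{2j+2}(y)=1$ which receive, during $[2j,2j+1]$, a kept arrow from an element of $A_j$ which is on.
\item An element of $X$ is on at time $t\in[2j+1,2j+3]$ if it received a kept arrow from $Y_j$ during $[2j+1,t]$ and had no recovery mark since.
\item Let $A_{j+1}$ be the set of $x\in X$ which are on during at least half of $[2j+2,2j+3]$.
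\end{itemize}
Set $N=\sup\{j:A_j\neq\emptyset\}$. The same construction can begin at any integer time $s$. We say that it is \emph{launched} if $x_0$ is infected at time $s$ and has no recovery mark in $[s,s+1]$. In this case, the individuals which are on are infected, so the process in $X\cup Y$ survives until time $s+2N$.

\begin{lemma}\label{lem:void}
There is a universal $c_0\in(0,1)$ such that, for all $j$ and all $Z\subset X$:
\[
 \P(A_{j+1}\cap Z=\emptyset\mid A_0,\dots,A_j)\le\e^{-c_0J(A_j,Z)}.
\]
\end{lemma}

\begin{proof}
Step $j$ uses only fresh randomness. Given the previous steps, the events $\{y\in Y_j\}$ are independent, with probability at least $c\,v(A_j,y)$. Given also $Y_j$, the events $\{x\notin A_{j+1}\}$ are independent. We claim that their probability is at most $\e^{-cr}$, where $r=v(x,Y_j)$.

For bounded $r$, use that $x\in A_{j+1}$ with probability at least $\e^{-2}(1-\e^{-r})$. For large $r$, count the kept arrows from $Y_j$ that $x$ receives during the first half unit of time it spends off after time $2j+2$. This is a Poisson variable with mean $r/2$. If $x\notin A_{j+1}$, it is at most one plus the number of recovery marks of $x$ in $[2j+2,2j+3]$, which has probability at most $\e^{-cr}$. This proves the claim.

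The conditional probability in the statement is thus at most:
\[
 \prod_{y\in Y}\Big(1-c\,v(A_j,y)\big(1-\e^{-c\,v(Z,y)}\big)\Big).
\]
We conclude using $v(Z,y)\le1$.
\end{proof}

\begin{lemma}[Contour estimate]\label{lem:peierls}
Let $T_0=\lceil2\Delta^6m\rceil$. For all integers $T\ge T_0$ and all $x_*\in X$:
\begin{enumerate}[(i)]
\item $\P(N\le T)\le1/10+T\e^{-c_0m/4}$;
\item $\P(T_0\le N\le T)\le T\e^{-c_0m/4}$;
\item $\P(N\ge T_0\text{ and }x_*\notin A_0\cup\dots\cup A_{T_0})\le1/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: contours.} Let $u\colon X\times\mathbb Z\to\{0,1\}$ have finite support. A \emph{flip} is a pair $(x,j)$ with $u(x,j)\neq u(x,j+1)$; we call $x$ its column and $j$ its time. Let $x\ne x'$ with $J(x,x')>0$. Link two flips with columns in $\{x,x'\}$ and times $j\le j'$ if these columns have no flip strictly between $j$ and $j'$, and $u(x,i)\neq u(x',i)$ for all $j<i\le j'$. To each connected component $\Sigma$ of the resulting graph, we associate the \emph{contour}:
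\[
 \chi(x,j)=\sum_{i<j\,:\,(x,i)\in\Sigma}\big(u(x,i+1)-u(x,i)\big).
\]
The contours sum to $u$.

The links created by one pair $\{x,x'\}$ split the flips of these two columns into consecutive runs, and $u(x,\cdot)-u(x',\cdot)$ vanishes between runs. Each run is included in $\Sigma$ or disjoint from it. So $\chi(x,j)-\chi(x',j)$ equals $u(x,j)-u(x',j)$ during the runs included in $\Sigma$, and vanishes otherwise. If $u(x,j)\ne u(x',j)$ and $(x',j)$ is a flip, this flip belongs to the current run. Therefore, whenever $J(x,x')>0$ (including $x=x'$):
\begin{equation}\label{eq:grad}
 \chi(x,j)-\chi(x',j+1)\in\big\{0,\ u(x,j)-u(x',j+1)\big\}.
\end{equation}
By irreducibility, $\nu(\chi)=-\chi(x,+\infty)$ does not depend on $x$. These numbers sum to $0$ over the contours of $u$.

\medskip
\emph{Step 2: energy.} Set:
\[
 E(\chi)=\sum_j\sum_{x,x'}J(x,x')\big(\chi(x,j)-\chi(x',j+1)\big)^2,
\]
and let $E^+(\chi)$ be the contribution of the terms where the difference is $+1$. Without the square, the sum telescopes to $\nu m$, because $J$ is symmetric. Hence:
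\begin{equation}\label{eq:balance}
 E^+=(E+\nu m)/2.
\end{equation}
Let $D$ be the diagonal matrix with entries $J(x,X)$. For $f,g\in\mathbb R^X$, we have:
\[
 \sum_{x,x'}J(x,x')(f(x)-g(x'))^2=\langle f,(D-J)f\rangle+\langle g,(D-J)g\rangle+\langle f-g,J(f-g)\rangle .
\]
As $J$ and $D-J$ are positive semi-definite, this is at least $\frac12\langle f-g,D(f-g)\rangle$. Let $F=|\Sigma|$, and let $H$ be the number of pairs $(\{x,x'\},j)$ with $J(x,x')>0$ and $\chi(x,j)\neq\chi(x',j)$. We obtain:
\begin{equation}\label{eq:energy}
 E\ge C_1LF/2\quad\text{and}\quad E\ge2\Delta^{-6}H.
\end{equation}

\medskip
\emph{Step 3: counting.} Consider all the contours, of all functions $u$, which have a flip at a given point. Such a contour is described by a spanning tree of $\Sigma$ (at most $4^F$ rooted plane shapes), the signs of the flips and, for each edge $e$ of the tree, a column (at most $\Delta^2$ choices) and a time increment $t_e\in\mathbb Z$. Each pair counted by $H$ is covered by at most four links, so $\sum_e|t_e|\le4H$. By \eqref{eq:energy}, we get $4E\ge C_1LF+\Delta^{-6}\sum_e|t_e|$, and thus:
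\[
 \sum_\chi\e^{-c_0E(\chi)/4}\le\sum_{F\ge1}\big(C\Delta^8\,\e^{-c_0C_1L/16}\big)^F\le\frac1{10}\cdot
\]
With \eqref{eq:balance}, this gives for all $z\ge0$:
\begin{equation}\label{eq:count}
 \sum_{\chi\,:\,\nu\ge0,\ E\ge z}\e^{-c_0E^+(\chi)}\le\frac1{10}\,\e^{-c_0z/4}.
\end{equation}

\medskip
\emph{Step 4: conclusion.} Let $u(\cdot,j)$ be the indicator of $A_j$ for $0\le j\le T$, and $0$ for other $j$. If a given $\chi$ is a contour of $u$, then by \eqref{eq:grad} each term of $E^+(\chi)$ with $j<T$ forces $x\in A_j$ and $x'\notin A_{j+1}$. On $\{N\le T\}$ this is also true for $j=T$. The terms with $j=T$ contribute at most $m$. Lemma~\ref{lem:void} thus gives:
\[
 \P(\chi\text{ is a contour of }u,\ N\le T)\le\e^{-c_0E^+},\qquad
 \P(\chi\text{ is a contour of }u)\le\e^{-c_0(E^+-m)}.
\]
A contour with $\nu>0$ satisfies $E\ge m$ by \eqref{eq:balance}, and has a flip in $\{x_0\}\times[-1,T]$. By \eqref{eq:count}, the probability that $N\le T$ and that such a contour exists is at most $(T+2)\e^{-c_0m/4}/10$.

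If there is no such contour, then all contours have $\nu=0$. Let $\chi$ be the contour of the flip $(x_0,-1)$, so that $\chi(x_0,0)=1$, and let $N'=\min(N,T)$. By construction, there are $x_j\in A_j$ for $j\le N'$ with $J(x_j,x_{j+1})>0$. By \eqref{eq:grad}, we have $\chi(x_{N'},N')=1$. As $\nu(\chi)=0$, the contour has a flip at time $N'$ or later, and its connectedness gives $H\ge N'$. So $E\ge4m$ when $N\ge T_0$. Now \eqref{eq:count} with $z=0$ gives (i), and with $z=4m$ it gives (ii).

For (iii), take $T=T_0$. The column $x_*$ has no flip, so all contours have $\nu=0$. The probability is therefore at most $\e^{c_0m}\e^{-c_0m}/10$.
\end{proof}

\subsection{Reservoirs}
Fix $S$ with $\ell(S)<\infty$, take the blocks of Lemma~\ref{lem:extract}, and choose a \emph{port} $x_i\in X_i$ in each. Going around an optimal tree for $S$ gives a walk of length at most $2\ell(S)$ which visits each individual at most $\Delta+1$ times. Select one visit to each port, and number the blocks in that order. For an interval $I$ of indices, let $V_I$ be the union of the blocks of $I$ and of the part of the walk between its first and last ports, which we call its \emph{ends}.

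An \emph{$I$-pattern} is an event $\mathcal E_1\cap\dots\cap\mathcal E_r$, where $\mathcal E_i$ depends only on the marks and arrows inside $V_{I_i}$, and $I_1,\dots,I_r$ are disjoint subintervals of $I$. Its weight is $\prod_i\P(\mathcal E_i)^{\alpha_i}$, with $\alpha_i=1/2$ if $I_i$ is a singleton and $\alpha_i=1/(4\Delta)$ otherwise. Let $\omega_I(\mathcal E)$ be the infimum of the total weights of the finite families of $I$-patterns which cover $\mathcal E$. This function is subadditive, and for disjoint $I_1,I_2\subset I$ we have:
\[
 \omega_I(\mathcal E_1\cap\mathcal E_2)\le\omega_{I_1}(\mathcal E_1)\,\omega_{I_2}(\mathcal E_2).
\]
An individual belongs to at most one block, and to at most $2\Delta$ of the sets $V_{I_i}$. So Lemma~\ref{lem:finner} gives $\P(\mathcal E)\le\omega_I(\mathcal E)$.

Given a set $K\subset V_I$, we say that a process in $V_I$ is \emph{active} when it meets $K$.

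\begin{definition}[Reservoir]
A $(\rho,h)$-reservoir is an interval $I$, with a set $K\subset V_I$ containing its ends and an integer $\theta\le\e^{40\rho}$, such that $\rho\ge\log C_1$, $h\ge200\rho$, $\max(\Delta,|V_I|,h)\le\e^\rho$, and the following holds.
\begin{enumerate}[(a)]
\item\label{Ra} For all $z\in K$, with probability at least $\e^{-\rho/20}$, the process in $V_I$ started from $z$ is active at times $0,1,\dots,\theta$ and infects both ends by time $\theta$.
\item\label{Rb} For $t\in\mathbb Z$, let $\mathcal C(t)$ be the event that, for some initial set at time $t-\theta-1$, the process in $V_I$ is active at times $t-\theta-1,\dots,t-1$ but not at time $t$. Then $\omega_I(\mathcal C(t))\le\e^{-h}$.
\end{enumerate}
\end{definition}

If a process in $V_I$ is active at times $s,\dots,s+\theta$ and inactive at a later integer time $t$, then $\mathcal C(t')$ occurs for some $t'\in(s,t]$. Hence, starting from any $z\in K$:
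\begin{equation}\label{eq:stay}
 \P(\text{active at times }0,1,\dots,T)\ge\e^{-\rho/20}-T\e^{-h}.
\end{equation}

\begin{proposition}\label{prop:block}
A block of mass $m$ is a $(\rho,h)$-reservoir with $\rho=100\log(\Delta m)$ and $h=c_0m/16$.
\end{proposition}

\begin{proof}
Take $K=X\cup Y$ and $\theta=\lceil(\Delta m)^{20}\rceil$. The numerical conditions hold as $m\ge C_1L$. From any non-empty state, an auxiliary process is launched one unit of time later with probability at least $c\Delta^{-3}$. By Lemma~\ref{lem:peierls}~(i) and (iii), it then satisfies $N>\theta$ and reaches the port within $T_0$ steps with probability at least $1/2$. This gives \ref{Ra}.

For \ref{Rb}, cut $[t-\theta-1,t-1]$ into windows of length $2T_0+3$. In each window which begins with a non-empty state, an auxiliary process with $N\ge T_0$ is launched with conditional probability at least $c\Delta^{-3}$. If this happens and the process is empty at time $t$, then $T_0\le N\le\theta$. We sum over the initial sets, and over the starting points of the auxiliary process. By Lemma~\ref{lem:peierls}~(ii), we get:
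\[
 \P(\mathcal C(t))\le2^{2\Delta m}\exp\Big(-c\Delta^{-3}\Big\lfloor\frac{\theta}{2T_0+3}\Big\rfloor\Big)+m\theta^2\e^{-c_0m/4}\le\e^{-c_0m/8}.
\]
Finally, $\omega_I(\mathcal C(t))\le\P(\mathcal C(t))^{1/2}$.
\end{proof}

\subsection{Renormalization}
Consider two reservoirs on disjoint intervals. Let $V'$ be the union of the part of the walk between their facing ends and of the blocks strictly between them. An \emph{attempt} to go from one of these ends to the other consists of a stopping time for the process in $V'$ started from the first end, and of an event known at that time, called success, on which the second end is infected. Attempts may use additional independent randomness.

\begin{definition}[Channel]
Let $\kappa\ge\sigma$. The two reservoirs are joined by a $(\kappa,\sigma)$-channel if $|V'|\le\e^\kappa$ and if, in each direction, there is an attempt with success probability $\e^{-\kappa}$ and mean duration at most $\e^{40\sigma}(1-\e^{-\kappa/2})$.
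\end{definition}

By giving up at time $0$ with a suitable probability, we can lower the success probability of an attempt. So $\kappa$ and $\sigma$ can be increased freely, as long as $\kappa\ge\sigma$.

\begin{lemma}[Merging]\label{lem:merge}
Let a $(\rho_1,h_1)$-reservoir and a $(\rho_2,h_2)$-reservoir be joined by a $(\sigma,\sigma)$-channel, with $\rho_i\le\sigma\le h_i/200$. Then the smallest interval $I$ containing both is a $(5\sigma/4,\,h_1+h_2-100\sigma)$-reservoir.
\end{lemma}

\begin{proof}
Take $K=K_1\cup K_2$ and $\theta=\lfloor\e^{49\sigma}\rfloor$. As $|V_I|\le3\e^\sigma$, the numerical conditions are clear. We set four goals for a process in $V_I$. Two of them are to infect each end of $I$. The two others are, for $i=1,2$, to contain at some integer time $s$ an individual $z\in K_i$ such that the process in $V_{I_i}$ started from $(z,s)$ is active at times $s,\dots,s+\theta_i$.

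Start from a state which meets, say, $K_1$. We may apply \ref{Ra} in the first reservoir, make one attempt through the channel, wait until the next integer time, and apply \ref{Ra} in the second reservoir. By Markov's inequality, the attempt succeeds within time $2\e^{41\sigma}$ with probability at least $\e^{-\sigma}/2$. So any prescribed goal is reached within time $\lfloor\e^{42\sigma}\rfloor$ with probability at least $\e^{-2\sigma}$.

Let $\mathcal F(s)$ be the event that, for some initial set at time $s$, the process in $V_I$ is active at times $s,\dots,s+\theta$ and misses a goal during this period. By the Markov property:
\[
 \P(\mathcal F(s))\le4\cdot2^{|V_I|}\exp(-\e^{5\sigma}/2)\le\exp\big(-4\Delta(h_1+h_2)\big),
\]
so that $\omega_I(\mathcal F(s))\le\e^{-h_1-h_2}$. On $\mathcal C(t)\setminus\mathcal F(t-\theta-1)$, the events $\mathcal C_1(t_1)$ and $\mathcal C_2(t_2)$ of the two reservoirs occur for some $t_1,t_2\in[t-\theta,t]$. Hence:
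\[
 \omega_I(\mathcal C(t))\le\big(1+(\theta+1)^2\big)\e^{-h_1-h_2},
\]
which gives \ref{Rb}. By \eqref{eq:stay}, the probability in \ref{Ra} is at least $\e^{-\sigma/20}-\theta\e^{-200\sigma}-\P(\mathcal F(0))\ge\e^{-\sigma/16}$, as required.
\end{proof}

A reservoir which is too weak to be merged still helps the infection to pass.

\begin{lemma}[Elimination]\label{lem:elim}
Let a $(\rho,200\sigma)$-reservoir lie between a $(\kappa_1,\sigma)$-channel and a $(\kappa_2,\sigma)$-channel. Together they form a $(\kappa,\sigma)$-channel with $\kappa=\kappa_1+\kappa_2-\sigma/4$.
\end{lemma}

\begin{proof}
We have $\rho\le\sigma$ and $\e^{\kappa_1}+\e^{\kappa_2}+\e^\sigma\le\e^\kappa$. By symmetry, we treat one direction. Set $p=\e^{-\sigma/20}$, $r=\lfloor\e^{2\sigma/5}\rfloor$ and $T=\lfloor\e^{41\sigma}\rfloor$. Make an attempt through the first channel. If it succeeds, reset the time to $0$, follow the process in the reservoir started from the infected end, and play at most $r$ rounds.

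A round begins at an integer time at which this process is active. Pick an infected $z\in K$, and wait at most $\theta$ for its descendants to reach the other end. If they do, make an attempt through the second channel. In case of failure, wait until the next integer time. We stop at the first success, or when the process is inactive at the end of a round.

Given the past, a round succeeds with probability at least $p\,\e^{-\kappa_2}$, and its mean duration is at most $3\e^{40\sigma}$. Let $q$ be the probability that some round succeeds. By \eqref{eq:stay} and Markov's inequality, all $r$ rounds are played with probability at least:
\[
 p-T\e^{-200\sigma}-3r\e^{40\sigma}/T-q\ge p/2-q.
\]
Thus $q\ge r(p/2-q)\,p\,\e^{-\kappa_2}$. It follows that $q\ge\frac14\min(p,rp^2\e^{-\kappa_2})\ge\e^{\sigma/4-\kappa_2}$, so the whole attempt succeeds with probability at least $\e^{-\kappa}$. Its mean duration is at most:
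\[
 \e^{40\sigma}\big(1-\e^{-\kappa_1/2}+3r\e^{-\kappa_1}\big)\le\e^{40\sigma}\big(1-\tfrac12\e^{-\kappa_1/2}\big)\le\e^{40\sigma}\big(1-\e^{-\kappa/2}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}~\ref{th:low}]
Assume first that $S$ has at least one block. By Proposition~\ref{prop:block}, the blocks are $(\rho_i,h_i)$-reservoirs. Let $\ell_i$ be the length of the walk between $x_i$ and $x_{i+1}$. Try to follow it edge by edge, waiting each time for the required arrow or for a recovery mark. An edge $e$ is crossed with probability $w_e/(1+w_e)\in[\e^{-L\ell(e)},1/2]$, so the mean duration is at most $2$. Hence consecutive blocks are joined by a channel with $\kappa_i=L\ell_i+\rho_i+\rho_{i+1}$.

We now shorten this chain. At each step, let $\sigma$ be the minimum of all the numbers $\kappa$ and $h/200$. We maintain two properties: every channel is a $(\kappa,\sigma)$-channel, and $\rho\le\kappa$ whenever a reservoir and a channel are adjacent.
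\begin{itemize}
\item If the minimum is reached at a channel, apply Lemma~\ref{lem:merge}. Then replace $\kappa$ by $\max(\kappa,5\sigma/4)$ in the channels adjacent to the new reservoir.
\item Otherwise it is reached at a reservoir. If this reservoir is the first or the last one, delete it together with its channel. If not, apply Lemma~\ref{lem:elim}.
\end{itemize}
The number $\sigma$ never decreases, so both properties are preserved. The quantity $\Phi=\sum h-800\sum\kappa$ does not decrease either. Indeed, its variation is at least $-100\sigma+800\sigma-400\sigma$ for a merging, at least $-200\sigma+800\sigma$ for a deletion, and $0$ for an elimination.

We end with a single reservoir, for which:
\[
 h\ge\sum_i(h_i-1600\rho_i)-1600L\,\ell(S)\ge\frac{c_0}{32}\sum_im_i-1600L\,\ell(S).
\]
Taking $T=\lfloor\e^{h-\rho/20}/2\rfloor$ in \eqref{eq:stay} gives $\E[\tau]\ge\e^{h/2}$. By Lemma~\ref{lem:extract}, we get $\log\E[\tau]\ge cM(S)-CL\,\ell(S)$. If $S$ has no block, this follows from the same lemma and $\E[\tau]\ge1$. It remains to maximize over $S$.
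\end{proof}

\section{Extinction}\label{sec:up}

\subsection{Cells}
Call an edge \emph{strong} if $w\ge\Delta^{-4}$; its length is then at most $5$. Let $w^s$ be the restriction of $w$ to strong edges, and let $M^s\le M$ be the corresponding mass. Given $H\subset\Omega$, relate two of its elements if they are joined by one or two strong edges. The classes of the equivalence relation so generated are the \emph{cells} of $H$. For a union $G$ of cells, set:
\[
 \mu(G)=|G|+M^s(G).
\]
Distinct cells have no common strong neighbor, so $M^s$ and $\mu$ are additive over cells.

\begin{lemma}\label{lem:cells}
There is $H\subset\Omega$ such that, with $U_0=\Omega\setminus H$:
\begin{enumerate}[(i)]
\item $w^s(H,y)<1$ for all $y\in U_0$;
\item $\norm{w^s_{U_0}}\le1/16$;
\item $\mu(Q)\le CL^2M^s(Q)$ for every cell $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha=c/L$ with $c$ small, and start from $H=\emptyset$. If some $y\notin H$ has $w^s(H,y)\ge1$, add it to $H$. Otherwise, add a minimal non-empty set $S\subset\Omega\setminus H$ such that:
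\begin{equation}\label{eq:dense}
 \sum_{y\notin H}\min(1,w^s(S,y))^2\ge\alpha^2|S|.
\end{equation}
Stop when neither step is possible. Then (i) holds.

Let $Q$ be a cell of the final set. Each element of $Q$ added by a step of the first kind contributes $1$ to $M^s(Q)$. By minimality, each set added by a step of the second kind lies in one cell. Sum \eqref{eq:dense} over those which lie in $Q$. For a fixed $y$, the values $w^s(S,y)$ which appear, the last one excepted, add up to less than $1$. So $y$ contributes at most $2\min(1,w^s(Q,y))^2$. Hence $|Q|\le(1+2\alpha^{-2})M^s(Q)$, which gives (iii).

Let $S,T\subset U_0$. Set $T'=\{y\in T:w^s(S,y)>1\}$ and $S'=\{x\in S:w^s(T',x)>1\}$. As \eqref{eq:dense} fails for all non-empty subsets of $U_0$, we have $|T'|\le\alpha^2|S|$ and $|S'|\le\alpha^2|T|$. For the same reason, the Cauchy--Schwarz inequality gives:
\[
 w^s(S,T)\le2\alpha\sqrt{|S||T|}+w^s(S',T').
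\]
Iterating, we get $w^s(S,T)\le3\alpha\sqrt{|S||T|}$. Lemma~\ref{lem:BL} with $d=\Delta$ gives (ii).
\end{proof}

If $H=\emptyset$, then $\norm w\le1/4$, and \eqref{eq:first} gives $\E[\tau]\le C\log(\e n)$. We assume from now on that $H\ne\emptyset$.

\subsection{Growing moats}
Let $\sigma_0=C_2L$, with $C_2$ a large universal constant, and set:
\[
 \sigma_k=4^k\sigma_0,\qquad r_k=100\sigma_k,\qquad\theta_k=\e^{2\sigma_k},\qquad s_k=\e^{-\sigma_k}.
\]
We see the network as a metric graph, in which an edge is a segment of length $\ell(x,y)$. We define increasing closed subsets $Z_k$ of this space, and families $\cA_k$ of disjoint unions of cells, called \emph{groups}. The pseudo-distance $d_k$ between two points is the least length, measured outside $Z_k$, of a curve joining them.

Each cell $Q$ is contained in a tree of length at most $10|Q|$. Let $Z_0$ be the union of these trees. The groups of $\cA_0$ are obtained by merging, transitively, the cells at distance $d_0\le2r_0$. The \emph{prize} of $G\in\cA_0$ is $\pi_0(G)=2\sigma_0\mu(G)$. Given level $k$, we proceed as follows.
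\begin{itemize}
\item For $G\in\cA_k$, let $B_k(G)=\{z:d_k(z,G)\le r_k\}$. Let $Z_{k+1}$ be the union of $Z_k$ and of all these balls.
\item A group $G\in\cA_k$ \emph{survives} if $\pi_k(G)>\sigma_k$. Otherwise it is \emph{exhausted}.
\item The groups of $\cA_{k+1}$ are obtained by merging, transitively, the survivors at distance $d_{k+1}\le2r_{k+1}$.
\end{itemize}
The cells or survivors which form a group are its \emph{children}. The prize of $G\in\cA_{k+1}$ is:
\begin{equation}\label{eq:prize}
 \pi_{k+1}(G)=\sum_{G'\text{ child of }G}\Big(\pi_k(G')-\frac{\sigma_k}2\Big)+2^{-k}\mu(G).
\end{equation}

By induction, each child of $G\in\cA_k$ lies in a connected subset of $Z_k$, and the balls $B_k(G)$ are connected and pairwise disjoint. A curve joining two groups must leave one ball and enter another. So, for distinct $G,G'\in\cA_k$:
\begin{equation}\label{eq:moat}
 d_{k+1}=0\ \text{ on }G\times G\qquad\text{and}\qquad d_{k+1}\le d_k-2r_k\ \text{ on }G\times G'.
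\end{equation}

All the groups of $\cA_0$ survive. Let $G\in\cA_k$ with $k\ge1$, and let $n_j$ be the number of groups of $\cA_j$ included in $G$. Prizes are positive, so \eqref{eq:prize} gives $\sum_{j<k}n_j\sigma_j/2\le3\sigma_0\mu(G)$. As $n_k\sigma_k\le4n_{k-1}\sigma_{k-1}$, we get:
\begin{equation}\label{eq:budget}
 \sum_{j\le k}n_j\sigma_j\le30\,\sigma_0\,\mu(G).
\end{equation}
In particular there is a last level $k_*$ with $\cA_{k_*}\ne\emptyset$. Moreover, if $G\in\cA_k$ is exhausted, then \eqref{eq:prize} gives $\mu(G)\le2^k\sigma_k\le\e^{\sigma_k}$.

\begin{proposition}\label{prop:steiner}
We have $\sigma_{k_*}\le CL^3\Lambda(C^{-1}L^{-3})$.
\end{proposition}

\begin{proof}
We build connected subsets $T_k$ of the metric graph by downward induction. Let $T_{k_*+1}$ be one element of a group of $\cA_{k_*}$. Given $T_{k+1}$, let $\cS_k$ be the set of groups $G\in\cA_k$ whose ball meets $T_{k+1}$. Collapse each of these balls to a point. From the image of $T_{k+1}$, extract a tree which contains these points and has all its leaves among them. Their degrees in this tree add up to at most $2|\cS_k|$.

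Now restore the balls. Join each point where the tree reaches a ball to the corresponding group, and join the children of each group together. This can be done inside the balls, using parts of $Z_k$, a length at most $r_k$ outside $Z_k$ for each such point, and a length at most $2r_k$ outside $Z_k$ for each child. We obtain a connected set $T_k\subset T_{k+1}\cup\bigcup_{G\in\cS_k}B_k(G)$ which contains all the groups of $\cS_k$.

The children of a group of $\cS_{k+1}$ lie in $T_{k+1}$, so they belong to $\cS_k$. Conversely, let $G\in\cS_k$ be a child of $G'\in\cA_{k+1}$. Then $B_{k+1}(G')\supset B_k(G)$ meets $T_{k+1}$. As the balls of level $k+1$ are disjoint, this forces $G'\in\cS_{k+1}$. Consequently, the union $S$ of the groups of $\cS_0$ is a disjoint union of exhausted groups, and $\cS_k$ is the set of groups of $\cA_k$ included in $S$. By \eqref{eq:budget}:
\[
 \sigma_{k_*}\le\sum_k\sigma_k|\cS_k|\le30\,\sigma_0\,\mu(S).
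\]
Let $l_k$ be the length of $T_k$ outside $Z_k$, and let $\cS_{-1}$ be the set of cells of $S$. The construction gives $l_k\le l_{k+1}+2r_k(|\cS_k|+|\cS_{k-1}|)$, so $l_0\le C\sigma_0\mu(S)$. The set $T_0$ meets $Z_0$ only along the trees of the cells of $S$. Thus $\ell(S)\le1+l_0+10|S|\le CL\mu(S)$.

By Lemma~\ref{lem:cells}~(iii), both $\ell(S)$ and $\sigma_{k_*}$ are at most $CL^3M(S)$. With $p=1/(2CL^3)$, we get $\Lambda(p)\ge M(S)/2$, and the result follows.
\end{proof}

\subsection{Multiscale analysis}
Let $U_k$ be the set of individuals which belong to no group of $\cA_k$. So $U_{k+1}$ is the union of $U_k$ and of the exhausted groups of level $k$, and $U_{k_*+1}=\Omega$.

A \emph{$k$-arc} between two cells $Q,Q'$ outside $U_k$ is either an arrow from $Q$ to $Q'\ne Q$, or a path which enters $U_k$ by an arrow from $Q$, stays in $U_k$, and ends with an arrow to $Q'$ (possibly with $Q'=Q$). Arcs with the same first and last arrows are counted once. By the Mecke formula, the intensity per unit time of those with duration in $\mathrm dt$ is:
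\[
 a_k(Q,Q';\mathrm dt)=\mathbf 1_{\{Q\neq Q'\}}w(Q,Q')\,\delta_0(\mathrm dt)+\sum_{y,y'\in U_k}w(Q,y)P_t^{U_k}(y,y')\,w(y',Q')\,\mathrm dt.
\]
We measure durations with $\varphi_k(t)=(1+t)\e^{s_kt}$, which is submultiplicative in $t$ and decreasing in $k$. Define the matrices:
\[
 \Gamma_k=\int_0^\infty\!\varphi_k(t)P_t^{U_k}\,\mathrm dt
 \quad\text{and}\quad
 \mathsf N_k(Q,Q')=\frac{\e^{d_k(Q,Q')/10}}{\sqrt{\mu(Q)\mu(Q')}}\int\varphi_k(t)\,a_k(Q,Q';\mathrm dt),
\]
with $\infty\cdot0=0$. We call $\mathsf N_k$ the \emph{level $k$ matrix} of the $k$-arcs, and use the same words for other families of arcs. Testing against the vector $(\sqrt{\mu(Q)})_{Q\subset G}$ shows that, for any union $G$ of cells:
\begin{equation}\label{eq:test}
 \int\varphi_k(t)\,a_k(G,G;\mathrm dt)\le\norm{\mathsf N_k}\,\mu(G),
\end{equation}
and similarly for other families.

A $k$-arc is \emph{short} if its duration is at most $\theta_k$, and \emph{long} otherwise. A group $G\in\cA_k$ is \emph{cut} on $[t,t+\theta_k]$ if no path in $G\cup U_k$, all of whose $k$-arcs are short, goes from $G\times(-\infty,t]$ to $G\times[t+\theta_k,\infty)$. This event is decreasing, and depends only on the time interval $[t-\theta_k,t+2\theta_k]$.

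\begin{proposition}\label{prop:msa}
Set $\varepsilon_k=31\e^{-20\sigma_k}$. For all $k\le k_*+1$, we have the following properties.
\begin{enumerate}[(i)]
\item $\norm{\mathsf N_k}\le28+\sum_{j<k}\varepsilon_j\le31$.
\item $\norm{\Gamma_k}\le\e^{5\sigma_k}$.
\item Each $G\in\cA_k$ is cut on $[0,\theta_k]$ with probability at least $\e^{-\pi_k(G)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We shall use twice the following observation. Forbid some arcs from a group $G$ to itself. Given everything except the arrows leaving the individuals of $G$, those which would begin a forbidden arc form a Poisson process. So Jensen's inequality gives:
\begin{equation}\label{eq:jensen}
 \P(\text{no forbidden arc})\ge\exp\big(-\E[\text{number of forbidden arcs}]\big).
\end{equation}

\medskip
\emph{Step 1: the level $0$.} Set $\tilde w=w\,\e^{\ell/10}$. On strong edges $\tilde w\le2w$. On the other edges $\tilde w\le\e^{1/10}w^{9/10}$, so that this part of $\tilde w$ has norm at most $1/8$. Hence $\norm{\tilde w_{U_0}}\le1/4$. By \eqref{eq:first} and the triangle inequality, the matrix $\Gamma_0(y,y')\e^{d_0(y,y')/10}$ has norm at most $\int_0^\infty(1+t)\e^{-t/2}\,\mathrm dt=6$. This gives (ii).

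The vectors $w^s(Q,\cdot)/\sqrt{\mu(Q)}$ on $U_0$ have disjoint supports, and norm at most $1$ by Lemma~\ref{lem:cells}~(i). No strong edge joins two distinct cells. Therefore:
\[
 \norm{\mathsf N_0}\le1/8+6\,(2+1/8)^2\le28.
\]

A group $G\in\cA_0$ is cut if, during $[0,1/\Delta]$, each of its elements has a recovery mark, there is no arrow inside its cells, and no $0$-arc from $G$ to $G$ is in progress. By \eqref{eq:test}, \eqref{eq:jensen} and the Harris inequality, this has probability at least $(2\Delta)^{-|G|}\e^{-|G|}\e^{-31\mu(G)}\ge\e^{-\pi_0(G)}$.

We now assume the three properties at level $k$.

\medskip
\emph{Step 2: lifetime of an exhausted group.} Let $G\in\cA_k$ be exhausted. Let $f(t)$ be the probability that a path in $G\cup U_k$ joins $G\times\{0\}$ to $G\times\{t\}$, and let $f_0(t)$ be the same probability when only short arcs are allowed. Cuts on the middle thirds of disjoint intervals of length $3\theta_k$ are independent. So (iii) gives $f_0(t)\le(1-\e^{-\sigma_k})^{\lfloor t/(3\theta_k)\rfloor}$. As $s_{k+1}=\e^{-4\sigma_k}$, we deduce that $\int\varphi_{k+1}f_0\le\e^{7\sigma_k}/2$. For long arcs, \eqref{eq:test} and $\mu(G)\le\e^{\sigma_k}$ give:
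\[
 \int_{t>\theta_k}\varphi_{k+1}(t)\,a_k(G,G;\mathrm dt)\le31\mu(G)\,\e^{-(s_k-s_{k+1})\theta_k}\le\e^{-7\sigma_k}.
\]
Split a path at its long arcs. The pieces occupy disjoint time intervals, so by the Mecke formula their contributions multiply. As $\varphi_{k+1}$ is submultiplicative, summing the geometric series gives:
\begin{equation}\label{eq:beta}
 \int_0^\infty\varphi_{k+1}(t)f(t)\,\mathrm dt\le\e^{7\sigma_k}.
\end{equation}

\medskip
\emph{Step 3: properties (i) and (ii).} Let $\mathsf N'$ be the level $k+1$ matrix of the $k$-arcs which join two distinct groups of $\cA_k$. By \eqref{eq:moat}, we have $\mathsf N'\le\e^{-20\sigma_k}\mathsf N_k$, so $\norm{\mathsf N'}\le\varepsilon_k$. Set $\Pi(Q,Q')=\e^{7\sigma_k}\sqrt{\mu(Q)\mu(Q')}$ if $Q$ and $Q'$ lie in the same exhausted group of $\cA_k$, and $\Pi(Q,Q')=0$ otherwise. Then $\norm\Pi\le\e^{8\sigma_k}$.

Call a $(k+1)$-arc \emph{new} if it visits $U_{k+1}\setminus U_k$. List the exhausted groups $G_1,\dots,G_j$ that it visits, with consecutive repetitions removed. The arc splits into $j$ sojourns and $j+1$ $k$-arcs joining distinct groups, where the $i$-th sojourn is a path from $G_i$ to $G_i$ in $G_i\cup U_k$. These pieces again occupy disjoint time intervals. We apply \eqref{eq:beta} to the sojourns, and use the triangle inequality for $d_{k+1}$, which vanishes on each $G_i$. The level $k+1$ matrix of the new arcs is thus at most $\sum_{j\ge1}\mathsf N'(\Pi\mathsf N')^j$. Its norm is at most $2\varepsilon_k^2\e^{8\sigma_k}\le\varepsilon_k$. The other $(k+1)$-arcs are $k$-arcs, so $\norm{\mathsf N_{k+1}}\le\norm{\mathsf N_k}+\varepsilon_k$.

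Let $\mathsf B$ be the matrix with columns $\mathbf 1_Q/\sqrt{\mu(Q)}$, which has norm at most $1$. Extend $\Gamma_k$ by $0$ outside $U_k$. The same splitting, for an arbitrary path in $U_{k+1}$, gives:
\[
 \Gamma_{k+1}\le\Gamma_k+(\mathrm{Id}+\Gamma_kw)\,\mathsf B\Big(\sum_{j\ge0}\Pi(\mathsf N'\Pi)^j\Big)\mathsf B^{\top}(\mathrm{Id}+w\Gamma_k).
\]
Hence $\norm{\Gamma_{k+1}}\le\e^{5\sigma_k}+2\e^{8\sigma_k}(1+\Delta\e^{5\sigma_k})^2\le\e^{20\sigma_k}=\e^{5\sigma_{k+1}}$.

\medskip
\emph{Step 4: property (iii).} Let $G\in\cA_{k+1}$ and $I=[0,\theta_{k+1}]$. Among the arcs from $G$ to $G$ whose time span meets $I$, forbid the new arcs, the $k$-arcs joining distinct children, and the long $k$-arcs. For each of these three families, the integral of $1+t$ against the intensity is at most $\varepsilon_k\mu(G)$. This follows from \eqref{eq:test}, Step 3 and the bound $31\e^{-s_k\theta_k}\le\varepsilon_k$. So the mean number of forbidden arcs is at most:
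\[
 3\theta_{k+1}\varepsilon_k\,\mu(G)\le2^{-k}\mu(G).
\]

Let $G'$ be a child of $G$, so that $\pi_k(G')>\sigma_k$. The interval $I$ contains at least $\e^{2\sigma_k}$ disjoint intervals of length $3\theta_k$. Hence $G'$ is cut on one of their middle thirds with probability at least:
\[
 \tfrac12\min\big(1,\e^{2\sigma_k-\pi_k(G')}\big)\ge\e^{-(\pi_k(G')-\sigma_k/2)}.
\]
If there is no forbidden arc, a path from $G$ to $G$ which crosses $I$ does so within one child and $U_k$, using short $k$-arcs. So $G$ is cut on $I$ if, in addition, each child is cut somewhere in $I$. All these events are decreasing. We conclude with the Harris inequality, \eqref{eq:jensen} and \eqref{eq:prize}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}~\ref{th:up}]
Take $k=k_*+1$, so that $U_k=\Omega$. By Proposition~\ref{prop:msa}~(ii):
\[
 \int_0^\infty\e^{s_kt}\,\P(\tau>t)\,\mathrm dt\le\sum_{x,y}\Gamma_k(x,y)\le n\,\e^{5\sigma_k}.
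\]
Thus $\P(\tau>t)\le n\,\e^{5\sigma_k-s_k(t-1)}$ for $t\ge1$. Integrating, we get:
\[
 \E[\tau]\le1+\e^{\sigma_k}(\log n+5\sigma_k+1)\le\e^{8\sigma_{k_*}}\log(\e n).
\]
Proposition~\ref{prop:steiner} ends the proof.
\end{proof}

\section{The threshold of sparse graphs}\label{sec:sparse}

We consider Example~\ref{ex:graph} on a sequence of connected graphs with degrees at most $\Delta$ and with $|\Omega_n|\to\infty$. We assume that all their subgraphs have average degree at most $a\ge1$; one can take $a=6$ for planar graphs. Let $\bar d(S)$ be the mean degree, in the whole graph, of the elements of $S$, and set:
\[
 d_*=\lim_{\varepsilon\downarrow0}\ \limsup_{n\to\infty}\ \max\big\{\bar d(S):S\subset\Omega_n\text{ connected},\ |S|\ge\varepsilon|\Omega_n|\big\}\in[1,\Delta].
\]
Let $\lambda_c$ be the supremum of the $\lambda\in(0,1]$ for which the disease is not endemic.

\begin{corollary}\label{cor:sparse}
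There is a universal constant $C_3$ such that:
\[
 \frac1{C_3\,aL^3\sqrt{d_*}}\le\lambda_c\le\frac{C_3\sqrt{aL}}{\sqrt{d_*}}\cdot
\]
\end{corollary}

\begin{proof}
Let $d_S(y)$ be the number of neighbors of $y$ in $S$, and let $B=\{y:d_S(y)>2a\}$. Counting the edges inside $S\cup B$ gives $\sum_{y\in B}d_S(y)\le a(|S|+|B|)$, hence $\sum_{y\in B}d_S(y)\le2a|S|$. Splitting \eqref{eq:mass} according to $B$, we get:
\begin{equation}\label{eq:sparse}
 \lambda^2\Big(\frac{\bar d(S)}{2a}-1\Big)\le\frac{M(S)}{|S|}\le2a\lambda^2\,\bar d(S)+2a\lambda .
\end{equation}

Let $\lambda=C_3\sqrt{aL/d_*}$. We may assume $\lambda\le1$, and we have $\lambda\ge1/\Delta$. For some $\varepsilon>0$ and infinitely many $n$, there is a connected set $S$ with $|S|\ge\varepsilon|\Omega_n|$ and $\bar d(S)\ge d_*/2$. It satisfies $\ell(S)\le2|S|$, and $M(S)\ge C_3^2L|S|/8$ by \eqref{eq:sparse}. For $C_3$ large, the disease is endemic by Theorem~\ref{th:main}~\ref{th:low}.

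Now let $\lambda=1/(C_3aL^3\sqrt{d_*})$ and $\varepsilon>0$. Replacing $S$ by the vertex set of an optimal tree, we may restrict the maximum defining $\Lambda$ to connected sets. For $n$ large, those with $|S|\ge\varepsilon|\Omega_n|$ have $\bar d(S)\le2d_*$, so $M(S)\le C_0^{-1}L^{-3}\ell(S)$ by \eqref{eq:sparse}. The others have $M(S)\le\Delta\varepsilon|\Omega_n|$. As $\varepsilon$ is arbitrary, the disease is not endemic by Theorem~\ref{th:main}~\ref{th:up}.
\end{proof}

\end{document}
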